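\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\pr}{pr}

\title[K\"ahler groups and Dehn fillings]
{K\"ahler groups and Dehn fillings of complex hyperbolic lattices}
\author{Claude}
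\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a rigidity theorem for homomorphisms from K\"ahler groups
to long Dehn fillings of non-uniform lattices in $\PU(n,1)$, $n\ge 2$.
For a ball quotient with large cusps, it determines when the fundamental
group of the Baily-Borel compactification is a K\"ahler group.
This never happens when the cusps are unipotent, even after passing
to a subgroup of finite index. It also shows that these singular
varieties are strongly rigid in the sense of Siu.
The main ingredient is the Siu-Sampson theorem for harmonic maps to
$\CAT(0)$ spaces with isolated cone points, which we prove
without studying the regularity of the singular set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\Gamma\subset \PU(n,1)$, $n\ge 2$, be a torsion free non-uniform
lattice, and let $B_\Gamma=\Gamma\backslash\BB^n$ be the ball quotient.
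Adding one point at each cusp gives its minimal (Baily-Borel)
compactification $B_\Gamma^*$, a normal projective
variety~\cite{BB,SY,Mok}. The group $\pi_1(B_\Gamma^*)$ is obtained from
$\Gamma$ by killing the cusp subgroups. It is a Dehn filling of $\Gamma$
in the sense of~\cite{Os,GM}, and it is word hyperbolic when the cusps
are large.

This paper studies whether such a group is a \textit{K\"ahler group},
i.e. the fundamental group of a compact K\"ahler manifold.
For unipotent cusps, killing only the centers of the cusp subgroups does
give a K\"ahler group, that of the toroidal compactification
(see~\cite{HS,Ey}). That group is not hyperbolic when the cusps are large.
The question for $\pi_1(B_\Gamma^*)$ is also a test case for the
comparison between fundamental groups of normal varieties and of smooth
ones~\cite{KK,ADH}. It is delicate because many of the known restrictions
on K\"ahler groups continue to hold for normal projective
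varieties~\cite{ADH}.

\subsection{Results}
We normalize the holomorphic sectional curvature of $\BB^n$ to be $-4$.
For a parabolic fixed point $c$ of $\Gamma$, let $\Gamma_c$ be its
stabilizer. We fix a $\Gamma$-invariant family of disjoint open
horoballs $H_c$. For a normal subgroup $N\subset\Gamma$,
we set $N_c=N\cap\Gamma_c$.

\begin{defi}\label{def:long}
The quotient $G=\Gamma/N$ is called a long filling if the following hold:
\begin{enumerate}
\item each $N_c$ has finite index in $\Gamma_c$, and the groups $N_c$
generate $N$;
\item every non-contractible loop in $N_c\backslash\partial H_c$ has length
greater than $2\pi$.
\end{enumerate}
The lattice $\Gamma$ is called deep if $(2)$ holds with $N_c=\Gamma_c$.
In this case $\pi_1(B_\Gamma^*)$ is a long filling.
\end{defi}

Condition (2) excludes only finitely many conjugacy classes of
non-trivial elements of $\Gamma$. By residual finiteness, every
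non-uniform lattice therefore has a subgroup of finite index
all of whose finite index subgroups are deep. Choosing it neat, we can
also make the cusp subgroups unipotent. By~\cite{Os,GM}, every
sufficiently deep Dehn filling along finite index normal subgroups of the
cusp subgroups is long. We do not assume that $\Gamma$ is arithmetic.

A long filling $G$ acts properly and cocompactly on the normal complex
space $X_N$ obtained from $N\backslash\BB^n$ by adding a point at each
cusp. Our main theorem describes all homomorphisms from K\"ahler groups
to $G$. Below, K\"ahler manifolds are connected, and
$\widetilde{Y}$ is the universal cover of $Y$.

\begin{thm}\label{intro:hom}\emph{(Theorem~\ref{thm:hom})}
Let $G$ be a long filling, $Y$ a compact K\"ahler manifold and
$\rho\colon\pi_1(Y)\to G$ a homomorphism. Then at least one of the
following holds:
\begin{enumerate}
\item $\rho$ factors through a virtually free group;
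\item $\rho$ factors through $\pi_1^{\rm orb}(C)$ for a holomorphic
fibration $Y\to C$ over a curve;
\item there is a $\rho$-equivariant holomorphic or anti-holomorphic map
$\widetilde{Y}\to X_N$.
\end{enumerate}
\end{thm}

For compact ball quotients, the corresponding result is due to
Siu~\cite{Siu}, Sampson~\cite{Sa} and Carlson-Toledo~\cite{CT}.

The group $N_c$ acts on the space $\CC^{n-1}$ of complex geodesics
ending at $c$. Let
\begin{align*}
A_c=N_c\backslash\CC^{n-1}.
\end{align*}
It is a quotient of an abelian variety by a finite group, and it is an
abelian variety if $N_c$ is unipotent. Using Theorem~\ref{intro:hom}, we
answer the above question as follows.

\begin{thm}\label{intro:Kahler}
\emph{(Theorem~\ref{thm:Kahler}, Corollary~\ref{cor:deep})}
Let $G$ be a long filling. If some $A_c$ is not simply connected, then
no finite index subgroup of $G$ is a K\"ahler group.
For a deep lattice $\Gamma$, the group $\pi_1(B_\Gamma^*)$ is a
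K\"ahler group if and only if every $A_c$ is simply connected.
\end{thm}

For example, let $\Gamma$ be deep with unipotent cusps. Then
$B_\Gamma^*$ is an aspherical projective variety whose singularities are
cones over abelian varieties, and in particular are log canonical.
Its fundamental group is torsion free, word hyperbolic, and not
virtually K\"ahler. In contrast, a projective variety with klt
singularities has the same fundamental group as its
resolution~\cite{Ta}.

We also extend Siu's strong rigidity theorem to these singular varieties.

\begin{thm}\label{intro:rigid}\emph{(Theorem~\ref{thm:rigid})}
Let $\Gamma$ be deep and let $Z$ be a normal projective variety.
Then every homotopy equivalence $Z\to B_\Gamma^*$ is homotopic to
a holomorphic or anti-holomorphic isomorphism.
\end{thm}

To prove these results, we give $X_N$ a $\CAT(0)$ metric which is
K\"ahler away from the cusps and conical near them. This is a K\"ahler
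analogue of the metrics of Mosher-Sageev~\cite{MS} and
Fujiwara-Manning~\cite{FM} for real hyperbolic manifolds.
The difficulty is that a harmonic map to $X_N$ may send a real
hypersurface to a cone point, so the usual cut-off argument for the Bochner
formula is not available. We overcome it by the following general result.

\begin{thm}\label{intro:Sampson}\emph{(Theorem~\ref{thm:Sampson})}
Let $X$ be a conical space in the sense of Definition~\ref{def:conical},
whose smooth part has non-positive complex sectional curvature.
Then every equivariant harmonic map from the universal cover of a compact
K\"ahler manifold to $X$ is pluriharmonic over the smooth part of $X$.
\end{thm}

Results of this kind were proved by Gromov-Schoen~\cite{GS} for Euclidean
buildings, and by Daskalopoulos-Mese~\cite{DM1,DM2} for DM-complexes and
the Weil-Petersson completion of Teichm\"uller space. They rest on
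showing that a singular set has codimension at least two, and
our cones do not belong to these classes of targets.
We instead show that the Laplacian of the pull-back metric is an
integrable function (Theorem~\ref{thm:L1}). For this we combine
stationarity with a theorem of De~Philippis-Rindler~\cite{DR} on singular
parts of measures.

\subsection{Plan of the paper}
In Section~\ref{sec:harm}, we study the pull-back metric of a harmonic map
to a conical space. In Section~\ref{sec:Sampson}, we deduce
Theorem~\ref{intro:Sampson}. In Section~\ref{sec:metric}, we construct the
metric on $X_N$. In Section~\ref{sec:hom}, we prove
Theorem~\ref{intro:hom}. Theorem~\ref{intro:Kahler} and
Theorem~\ref{intro:rigid} are proved in Section~\ref{sec:appl}.

\section{Harmonic maps to conical spaces}\label{sec:harm}
In this section, the domain is an arbitrary Riemannian manifold
$(M,g_M)$ of dimension $d\ge2$, and all statements are local on $M$.
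We write $\Delta=\tr\nabla^2$, both for functions and for tensors.

\subsection{Conical spaces}
For a closed Riemannian manifold $(S,g_S)$, let $C(S)$ be the cone
with metric $dr^2+r^2g_S$. The Hessian of $r^2/2$ on its smooth part
equals the metric.

\begin{defi}\label{def:conical}
A conical space is a proper $\CAT(0)$ space $X$ with a closed discrete
subset $\vV$ such that:
\begin{enumerate}
\item $X^\circ=X\setminus\vV$ is a smooth manifold, on which the distance
is locally given by a smooth Riemannian metric $g_X$;
\item each $v\in\vV$ has a neighborhood isometric to a neighborhood of
the tip of $C(S_v)$, where $S_v$ is a closed Riemannian manifold without
closed geodesics of length at most $2\pi$.
\end{enumerate}
\end{defi}

For a locally Lipschitz map $w\colon M\to X$, we define the tensor $h_w$
to be $w^*g_X$ on $w^{-1}(X^\circ)$ and zero on $w^{-1}(\vV)$.
At almost every point, $h_w(\xi,\xi)^{1/2}$ is the metric derivative of $w$
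in the direction $\xi$. Indeed the metric derivative vanishes at density
points of $w^{-1}(\vV)$. The energy of $w$ is $\int\tr h_w$.

Let $f\colon M\to X$ be \textit{harmonic}, i.e. locally energy minimizing.
It is locally Lipschitz by~\cite[Theorem~2.4.6]{KS}. We set
\begin{align*}
\Omega=f^{-1}(X^\circ),\quad \Sigma=f^{-1}(\vV),\quad
h=h_f,\quad e=\tr h.
\end{align*}
On the open set $\Omega$, the map $f$ is a smooth harmonic map.
Comparing $f$ with its compositions with diffeomorphisms of $M$ gives the
stationarity equation
\begin{align}\label{stationary}
\dv\left(h-\tfrac12 e\,g_M\right)=0
\end{align}
in the sense of distributions on all of $M$.
The goal of this section is the following theorem.

\begin{thm}\label{thm:L1}
We have $h\in W^{1,2}_{\rm loc}(M)$ and $\Delta h\in L^1_{\rm loc}(M)$.
\end{thm}

\subsection{Functions whose Laplacian is a measure}\label{subsec:measure}
We recall some standard facts from potential theory (see~\cite{Po}).
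A function $\psi\in W^{1,2}_{\rm loc}$ has a Lebesgue value
$\widetilde\psi$ outside a set of capacity zero.
Let $u$ be a locally bounded function such that $\Delta u$ is a Radon
measure. Then $u\in W^{1,2}_{\rm loc}$, the measure $\Delta u$ vanishes on
sets of capacity zero, and
\begin{align}\label{parts}
\int\widetilde\psi\,d(\Delta u)=-\int\langle\nabla\psi,\nabla u\rangle
\end{align}
for every bounded $\psi\in W^{1,2}$ with compact support.
For two such functions $u_1,u_2$, it follows that
\begin{align}\label{product}
\Delta(u_1u_2)=\widetilde u_1\Delta u_2+\widetilde u_2\Delta u_1
+2\langle\nabla u_1,\nabla u_2\rangle.
\end{align}

\begin{lem}\label{lem:zero}
Let $u\ge0$ be as above, and suppose that $|\nabla u|^2\le uF$ almost
everywhere for some non-negative $F\in L^1_{\rm loc}$. Then the restriction
of $\Delta u$ to $\{\widetilde u=0\}$ is zero.
\end{lem}
\begin{proof}
Let $\eta$ be a test function, and put $\psi=\eta(1-u/\epsilon)_+$
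in (\ref{parts}). As $\epsilon\to0$, the left hand side tends to
$\int_{\{\widetilde u=0\}}\eta\,d(\Delta u)$. The absolute value of the
right hand side is at most
\begin{align*}
\int_{\{0<u<\epsilon\}}\bigl(|\eta|F+|\nabla\eta||\nabla u|\bigr),
\end{align*}
which tends to zero.
\end{proof}

\subsection{The Laplacian of the pull-back metric}
The next lemma uses the comparison of $f$ with its translates, as
in~\cite[Section~2.4]{KS}. For Bochner inequalities for the function $e$,
see~\cite{Fr,ZZZ}. Singular parts of measures are always taken with
respect to the Lebesgue measure.

\begin{lem}\label{lem:measure}
We have $h\in W^{1,2}_{\rm loc}$, and $\Delta h$ is a Radon measure whose
singular part is positive semi-definite. Moreover $|\nabla df|^2$ is
integrable on $\Omega\cap K$ for every compact set $K\subset M$.
\end{lem}
\begin{proof}
We work in a coordinate ball. Let
$a^{ij}=(\det g_M)^{1/2}g_M^{ij}$ and $L=\partial_ia^{ij}\partial_j$,
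and write $a\cdot h=a^{ij}h_{ij}$. Fix $Z\in\RR^d$ and a test function
$\eta\ge0$. For small $t>0$, we set
\begin{align*}
f_0=f,\quad f_1=f(\,\cdot+tZ),\quad a_0=a,\quad a_1=a(\,\cdot+tZ),
\quad \delta=d_X(f_0,f_1),
\end{align*}
and $h_k=h_{f_k}$. The map $f_k$ minimizes $\int a_k\cdot h_w\,dx$.

Where $f_0(x)\in X^\circ$, let $W_0(x)$ be the initial velocity of the
geodesic $[0,1]\to X$ from $f_0(x)$ to $f_1(x)$.
Each point of this geodesic is a Lipschitz function of $x$, by convexity of
the distance. Hence $W_0$ is locally Lipschitz on $\Omega$.
Let $b_0$ be the one form $\langle W_0,df_0\rangle$, extended by zero
over $\Sigma$. We define $b_1$ in the same way, exchanging $f_0$ and $f_1$.
The first variation formula~\cite[II.3.6]{BH} gives
\begin{align}\label{firstvar}
d(\delta^2)=-2(b_0+b_1)
\end{align}
almost everywhere. This includes the sets $f_k^{-1}(\vV)$, on which the
metric derivative of $f_k$ vanishes almost everywhere.

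For small $s>0$, let $w_s(x)$ be the point with parameter $s\eta(x)$ on
the above geodesic. Convexity of the distance gives
\begin{align}\label{convex}
h_{w_s}(\xi,\xi)^{1/2}\le(1-s\eta)h_0(\xi,\xi)^{1/2}
+s\eta\,h_1(\xi,\xi)^{1/2}+s\delta|d\eta(\xi)|.
\end{align}
So $(h_{w_s}-h_0)/s$ is uniformly bounded above, and it tends to zero
almost everywhere on $\Sigma$. Near a point of $\Omega$ we have
$w_s=\exp_{f_0}(s\eta W_0)$ for small $s$, and the limit is the quadratic
form
\begin{align*}
\xi\mapsto 2\eta\langle\nabla_\xi W_0,df_0(\xi)\rangle
+2d\eta(\xi)b_0(\xi).
\end{align*}
The inequality (\ref{convex}) with $\eta$ replaced by $1$ shows that
\begin{align*}
2\langle\nabla_\xi W_0,df_0(\xi)\rangle\le(h_1-h_0)(\xi,\xi).
\end{align*}
Also $h_1-h_0\ge0$ on $\Sigma$. By the minimality of $f_0$ and Fatou's
lemma, we obtain
\begin{align*}
0\le\int\bigl(\eta\,a_0\cdot(h_1-h_0)+2a_0(d\eta,b_0)\bigr)\,dx.
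\end{align*}
We add the same inequality with the indices $0$ and $1$ exchanged, and use
(\ref{firstvar}). The result is
\begin{align*}
\int\delta^2L\eta\,dx\ge\int\bigl(\eta\,(a_1-a_0)\cdot(h_1-h_0)
-2(a_1-a_0)(d\eta,b_1)\bigr)\,dx.
\end{align*}

We divide by $t^2$ and let $t\to0$. We have $\delta^2/t^2\to h(Z,Z)$ and
$b_1/t\to-h(Z,-)$, boundedly and in measure. On $\Sigma$, the second limit
follows from $|b_1|\le Ct(\tr h_1)^{1/2}$ and the convergence $h_1\to h$ in
$L^1$. The quotient $(h_1-h_0)/t$ tends to $\partial_Zh$ as a
distribution. Therefore
\begin{align}\label{positive}
L\bigl(h(Z,Z)\bigr)-\partial_Za\cdot\partial_Zh
+2\partial_i\bigl(\partial_Za^{ij}\,h(Z,\partial_j)\bigr)\ge0
\end{align}
as a distribution. In particular the left hand side is a Radon measure.

By polarization, each $Lh_{ij}$ is a sum of a measure and first derivatives
of bounded functions. It lies in $W^{-1,p}_{\rm loc}$ for $1<p<d/(d-1)$,
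so $h\in W^{1,p}_{\rm loc}$ by elliptic regularity. The first order terms
in (\ref{positive}) are then functions. Hence $Lh_{ij}$ is a measure, and
the matrix of singular parts is positive semi-definite.
By Subsection~\ref{subsec:measure}, we have $h\in W^{1,2}_{\rm loc}$.
The component $(\Delta h)_{ij}$ differs from $(\det g_M)^{-1/2}Lh_{ij}$ by
terms of order at most one, so the first assertion holds.

The sectional curvature of $X^\circ$ is non-positive. So the Bochner formula
gives $|\nabla df|^2\le\frac12\Delta e+Ce$ on $\Omega\cap K$.
Since $\Delta e$ is a Radon measure on $M$, the second assertion follows.
\end{proof}

\subsection{The rank over a cone point}
The condition on closed geodesics in Definition~\ref{def:conical} enters
through the following lemma.

\begin{lem}\label{lem:rank}
If $x\in\Sigma$ is a Lebesgue point of $h$, then
$\rank\widetilde h(x)\le1$.
\end{lem}
\begin{proof}
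Let $H=\widetilde h(x)$ and $v=f(x)$, and suppose that $\rank H\ge2$.
Near $x$ we regard $f$ as a map to $C(S_v)$, and set $q=(r\circ f)^2/2$.
We have $\Delta q=e$ on $\Omega=\{q>0\}$. Hence
$\Delta\chi(q)\ge\chi'(q)e$ for every smooth convex function $\chi$ which
vanishes near zero. Letting $\chi'$ increase to $1$ on $(0,\infty)$,
we obtain $\Delta q\ge e$ as distributions near $x$.

Take normal coordinates at $x$, and use the dilations of the cone to define
$f_\lambda(y)=\lambda^{-1}f(\lambda y)$. These maps are uniformly
Lipschitz. Along a sequence $\lambda\to0$, they converge locally uniformly
to a Lipschitz map $f_\infty\colon\RR^d\to C(S_v)$ which sends $0$ to the
tip. Let $q_\infty=(r\circ f_\infty)^2/2$. Since $x$ is a Lebesgue point,
we have $\Delta q_\infty\ge\tr H>0$. So the open set $\{q_\infty>0\}$ is
not empty. Let $U$ be one of its connected components.

On $U$ the convergence is smooth by elliptic estimates. Thus $f_\infty$ is
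harmonic on $U$, with constant pull-back metric $H$. The Bochner formula
gives $\nabla df_\infty=0$ on $U$. Hence $q_\infty|_U$ is a quadratic
polynomial with Hessian $H$.

As $0\notin U$, there is a point $y_0\in\partial U$. The polynomial vanishes
at $y_0$, and so does its differential, because
$|dq_\infty|\le Cq_\infty^{1/2}$. Therefore
\begin{align*}
q_\infty(y)=\tfrac12H(y-y_0,y-y_0),\quad y\in U.
\end{align*}
In particular $\partial U\subset y_0+\ker H$. The complement of this affine
subspace is connected, so it equals $U$.

Choose a two dimensional plane through $y_0$ on which $H$ is positive
definite, and let $\gamma$ be its $H$-unit circle with center $y_0$,
parametrized by arc length. The curve $f_\infty\circ\gamma$ has unit speed
and lies in $\{r=1\}=S_v$. Its acceleration in the cone is
$-df_\infty(\gamma-y_0)$. The vector $df_\infty(\gamma-y_0)$ has length
one and $dr$ takes the value one on it, so it equals $\partial_r$.
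Thus $f_\infty\circ\gamma$ is a closed geodesic of length $2\pi$ in $S_v$,
which is a contradiction.
\end{proof}

\subsection{Vanishing of the singular part}
We use the following special case of the theorem of De~Philippis-Rindler.

\begin{thm}\emph{(\cite[Theorem~1.1]{DR})}\label{thm:DR}
Let $\mathbf{m}$ be a Radon measure on an open subset of $\RR^d$ with
values in $d\times d$ matrices. Suppose that $\dv\mathbf{m}$ is a Radon
measure. Then the matrix $d\mathbf{m}/d|\mathbf{m}|$ is not invertible at
almost every point for the singular part of $|\mathbf{m}|$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
Let $\mu$ be the singular part of $\Delta h$. By Lemma~\ref{lem:measure},
it remains to show that $\mu=0$. We can write $\mu=A\tr\mu$, where $A$ is
positive semi-definite with trace one. The measure $\mu$ is concentrated on
$\Sigma$, since $h$ is smooth on $\Omega$. It is also concentrated on
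the Lebesgue points of $h$, by Subsection~\ref{subsec:measure}.

Consider the two functions $e$ and
\begin{align*}
\sigma=\tfrac12\bigl(e^2-|h|^2\bigr).
\end{align*}
On $\Omega$ they equal $|df|^2$ and $|\wedge^2df|^2$. Hence
\begin{align*}
|\nabla e|^2\le4e|\nabla df|^2,\quad
|\nabla\sigma|^2\le C\sigma e|\nabla df|^2
\end{align*}
on $\Omega$. Their gradients vanish almost everywhere on $\Sigma$.
By (\ref{product}), the distribution $\Delta\sigma$ is a measure with
singular part $\langle\widetilde e\,g_M-\widetilde h,\mu\rangle$.
In view of Lemma~\ref{lem:measure}, we can apply Lemma~\ref{lem:zero} to
both functions.

Applied to $e$, it shows that $\widetilde h\ne0$ almost everywhere for
$\tr\mu$. By Lemma~\ref{lem:rank}, we then have
$\widetilde h=\widetilde e\,\nu\otimes\nu$ with $\widetilde e>0$ and
$|\nu|=1$. In particular $\widetilde\sigma=0$ at these points.
Applied to $\sigma$, the lemma now gives $\tr A-A(\nu,\nu)=0$.
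As $A$ is positive semi-definite, we conclude that $A=\nu\otimes\nu$.

Let $T=h-\frac12e\,g_M$. The singular part of the measure $\Delta T$ is
\begin{align}\label{polar}
\left(\nu\otimes\nu-\tfrac12g_M\right)\tr\mu.
\end{align}
The commutator of $\dv$ and $\Delta$ is a differential operator of order
one. So (\ref{stationary}) implies $\dv\Delta T\in L^2_{\rm loc}$.
In coordinates, the Euclidean divergence of $\Delta T$ is therefore a
measure, and Theorem~\ref{thm:DR} applies. On the other hand, the
tensor in (\ref{polar}) has eigenvalues $\pm1/2$, so it is invertible.
It follows that $\tr\mu=0$, hence $\mu=0$.
\end{proof}

\section{The Siu-Sampson theorem for conical spaces}\label{sec:Sampson}
In this section, we use Theorem~\ref{thm:L1} to integrate the
Siu-Sampson formula across the preimage of the cone points.

\subsection{Pluriharmonicity}
We extend the metric and the curvature tensor of $X^\circ$ complex
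multilinearly. The \textit{complex sectional curvature} is
\begin{align*}
K(Z,W)=\langle R(Z,W)\overline W,\overline Z\rangle,\quad
Z,W\in T_xX^\circ\otimes\CC.
\end{align*}
For a map $f$ from a K\"ahler manifold, we write $f_i$ and $f_{i\bar j}$
for the components of $df$ and $\nabla df$ in a unitary frame
$\{\epsilon_i\}$ of the $(1,0)$-tangent bundle.

\begin{thm}\label{thm:Sampson}
Let $X$ be a conical space with $K\le0$ on $X^\circ$, and $Y$ a compact
K\"ahler manifold. Let $f\colon\widetilde Y\to X$ be a harmonic map which is
equivariant for an isometric action of $\pi_1(Y)$ on $(X,\vV)$.
Then on $\Omega=f^{-1}(X^\circ)$ we have
\begin{align*}
f_{i\bar j}=0,\quad K(f_i,f_j)=0\quad\text{for all }i,j.
\end{align*}
\end{thm}
\begin{proof}
The tensor $h$ and the sets $\Omega$, $\Sigma$ descend to $Y$. We denote
them by the same letters. Consider the complex vector field
\begin{align*}
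V=\sum_{i,j}(\nabla_{\bar j}h_{ij})\,\overline\epsilon_i
\end{align*}
on $Y$. By Theorem~\ref{thm:L1}, it lies in $L^2$. It vanishes almost
everywhere on $\Sigma$, because $h$ vanishes there.

On $\Omega$, the equation $\sum_jf_{j\bar j}=0$ gives
$\sum_j\nabla_{\bar j}h_{ij}=\sum_j\langle f_{i\bar j},f_j\rangle$.
We differentiate once more and commute $\nabla_{\bar i}$ with
$\nabla_{\bar j}$. The curvature of $Y$ has type $(1,1)$, so it does not
contribute. This gives the formula of Siu and Sampson~\cite{Siu,Sa}:
\begin{align*}
Q:=\dv V=\sum_{i,j}|f_{i\bar j}|^2-\sum_{i,j}K(f_i,f_j)\ge0
\quad\text{on }\Omega.
\end{align*}

By Theorem~\ref{thm:L1}, the tensor $F=(1-\Delta)h$ is integrable. We have
$V=PF$ for a classical pseudo-differential operator $P$ of order $-1$.
Take $V_\lambda$ and $E_\lambda$ as in Lemma~\ref{lem:Lip} below.
Almost everywhere outside $E_\lambda$, the function $\dv V_\lambda$ equals
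$Q$ on $\Omega$ and zero on $\Sigma$. Since
$\int_Y\dv V_\lambda=0$, we obtain
\begin{align*}
\int_{\Omega\setminus E_\lambda}Q
=\Bigl|\int_{E_\lambda}\dv V_\lambda\Bigr|
\le C\lambda|E_\lambda|\to0\quad(\lambda\to\infty).
\end{align*}
As $Q\ge0$ and $|E_\lambda|\to0$, it follows that $Q=0$ on $\Omega$.
\end{proof}

\subsection{Lipschitz approximation}
It remains to prove the lemma used above. It is a variant of known
consequences of the Calder\'on-Zygmund decomposition (see~\cite{APR} for
convolution kernels).

\begin{lem}\label{lem:Lip}
Let $V=PF$ be a vector field on a compact manifold of dimension $d\ge2$,
where $F$ is integrable and $P$ is a classical pseudo-differential operator
of order $-1$. Then for large $\lambda$ there are a measurable set
$E_\lambda$ and a Lipschitz vector field $V_\lambda$ such that
\begin{align*}
V_\lambda=V\text{ outside }E_\lambda,\quad
\|\nabla V_\lambda\|_\infty\le C\lambda,\quad
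\lim_{\lambda\to\infty}\lambda|E_\lambda|=0.
\end{align*}
\end{lem}
\begin{proof}
We first consider a scalar operator $P$ on $\RR^d$ with compactly supported
kernel $k$. It is bounded from $L^2$ to $W^{1,2}$, and
\begin{align*}
|\partial_x^\alpha\partial_y^\beta k(x,y)|
\le C_{\alpha,\beta}|x-y|^{1-d-|\alpha|-|\beta|}.
\end{align*}
We claim that $PF$ is $C\lambda$-Lipschitz outside a set of measure at
most $C\|F\|_1/\lambda$.

Let $F=F_0+\sum_{j\ge1}F_j$ be the Calder\'on-Zygmund decomposition at
height $\lambda$. For $j\ge1$, the function $F_j$ has mean zero and is
supported on a cube with center $c_j$ and diameter $\ell_j$. We have
\begin{align*}
\|F_0\|_2^2\le C\lambda\|F\|_1,\quad
\sum_{j\ge1}\|F_j\|_1\le2\|F\|_1,\quad
\sum_{j\ge1}\ell_j^d\le C\|F\|_1/\lambda.
\end{align*}
The function $PF_0$ is $C\lambda$-Lipschitz where the maximal function of
$|\nabla PF_0|$ is at most $\lambda$. The complement of that set has measure
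at most $C\lambda^{-2}\|F_0\|_2^2\le C\|F\|_1/\lambda$.

For $j\ge1$, let $m_j(x)=\ell_j\|F_j\|_1|x-c_j|^{-d-1}$.
If $|x-c_j|\ge2\ell_j$, then
\begin{align*}
|PF_j(x)|\le C|x-c_j|m_j(x),\quad|\nabla PF_j(x)|\le Cm_j(x).
\end{align*}
For $x,x'$ outside the ball $B(c_j,4\ell_j)$, it follows that
\begin{align*}
|PF_j(x)-PF_j(x')|\le C|x-x'|\bigl(m_j(x)+m_j(x')\bigr).
\end{align*}
Indeed we use the gradient bound if $4|x-x'|\le\max(|x-c_j|,|x'-c_j|)$,
and the other bound otherwise. The integral of $\sum_jm_j$ outside the
union of these balls is at most $C\|F\|_1$. Removing the balls and the set
where $\sum_jm_j>\lambda$, we obtain the claim.

Now write $F$ as the sum of a smooth function and a function of
arbitrarily small $L^1$-norm. The claim shows that $PF$ is
$C\lambda$-Lipschitz outside a set of measure $o(1/\lambda)$.
The set $\{|PF|>\lambda\}$ also has measure $o(1/\lambda)$, since $PF$ is
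integrable. Outside these two sets, $PF$ agrees with a $C\lambda$-Lipschitz
function on $\RR^d$ which is bounded by $C\lambda$.
The lemma follows by a partition of unity.
\end{proof}

\section{Conical K\"ahler metrics on long fillings}\label{sec:metric}
In this section, we fix a long filling $G=\Gamma/N$ and make $X_N$ into a
conical space.

\subsection{Neighborhoods of cusps}\label{subsec:cusp}
For a parabolic fixed point $c$, we choose Siegel coordinates
$(z,w)\in\CC^{n-1}\times\CC$ such that
\begin{align*}
\BB^n=\{t<0\},\quad H_c=\{t<-1\},\quad t=|z|^2-\Imm w.
\end{align*}
The group $\Gamma_c$ lies in the semi-direct product of the Heisenberg
group and $U(n-1)$, and this group preserves $t$.
The complex hyperbolic metric has the potential $-\log(-t)$.

The quotient of $H_c$ by the vertical translations in $N_c$ is a punctured
disk bundle over $\CC^{n-1}$. We add its zero section and divide by the
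remaining action of $N_c$. This gives a complex space $\widehat U_c$ with
quotient singularities and a holomorphic map
\begin{align*}
\pr\colon\widehat U_c\to A_c,\quad(z,w)\mapsto z,
\end{align*}
which is a homotopy equivalence. The zero section has negative normal
bundle. Its contraction is a modification
\begin{align}\label{modif}
\widehat U_c\to U_c=(N_c\backslash H_c)\cup\{v_c\}
\end{align}
onto a normal complex space (see~\cite{Mok}).
The space $X_N$ is obtained by gluing the $U_c$ to $N\backslash\BB^n$.
Let $\vV$ be the set of the points $v_c$.

By Definition~\ref{def:long}~(1) and van Kampen's theorem, $X_N$ is simply
connected. The group $G$ acts on it properly with quotient $B_\Gamma^*$,
and the action on $X_N^\circ=N\backslash\BB^n$ is free.

\subsection{The metric and its curvature}
We use the Calabi ansatz. By Definition~\ref{def:long}~(2), we can fix
$0<\beta<1$ such that all non-contractible loops in all
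$N_c\backslash\partial H_c$ have length greater than $2\pi/\beta$.
Choose $\beta<\tau_1<1$ and a smooth convex function $\psi$ on $[0,\infty)$
with
\begin{align*}
\psi(\tau)=\beta\text{ near }0,\quad
\psi(\tau)=\tau\text{ for }\tau\ge\tau_1.
\end{align*}
Then $0\le\psi'\le1$ and $\psi\ge\tau$. Let $\tau(t)$ be the solution of
$d\tau/dt=\tau\psi(\tau)$ with $\tau(-1)=1$. It equals $-1/t$ where
$\tau\ge\tau_1$, and tends to zero as $t\to-\infty$.

Let $\Phi(t)$ be a primitive of $\tau(t)$. On each $H_c$, we replace the
complex hyperbolic metric by the K\"ahler metric with potential $\Phi$.
With $\theta=d\Ree w+2\Imm(\bar z\cdot dz)$, it is
\begin{align}\label{metric}
g_X=\tau|dz|^2+\tau\psi|\partial t|^2
=\frac{d\tau^2}{4\tau\psi}+\tau|dz|^2+\frac{\tau\psi}{4}\theta^2.
\end{align}
It agrees with the old metric for $\tau\ge\tau_1$. So we obtain a
$G$-invariant K\"ahler metric on $X_N^\circ$. We call the complement of the
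closed neighborhoods $\{\tau\le\tau_1\}\subset U_c$ the \textit{thick part}
of $X_N$.

\begin{lem}\label{lem:curv}
The curvature operator of $g_X$ is negative semi-definite. On the thick
part, $K(Z,W)=0$ holds only if the $(1,1)$-part of $Z\wedge W$ is zero.
\end{lem}
\begin{proof}
By homogeneity, it is enough to compute at $z=0$. Let $z_0=iw/2$, so that
$t=|z|^2+z_0+\bar z_0$. The indices $i,j,k,l$ run from $1$ to $n-1$.
At $z=0$ the metric is diagonal, with $g_{0\bar0}=\Phi''$ and
$g_{i\bar j}=\Phi'\delta_{ij}$. The curvature is given in terms of the
derivatives of the potential by
\begin{align*}
R_{a\bar bc\bar d}=-\Phi_{ac\bar b\bar d}
+g^{p\bar q}\Phi_{ac\bar q}\Phi_{p\bar b\bar d}.
\end{align*}
Up to the K\"ahler symmetries, its non-zero components are
\begin{align*}
R_{0\bar00\bar0}&=-\Phi''''+(\Phi''')^2/\Phi'',\\
R_{0\bar0i\bar j}&=\bigl(-\Phi'''+(\Phi'')^2/\Phi'\bigr)\delta_{ij},\\
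R_{i\bar jk\bar l}&=-\Phi''(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}).
\end{align*}
We substitute $\Phi'=\tau$ and $d/dt=\tau\psi\,d/d\tau$, and pass to a
unitary frame. The three coefficients become $-\kappa_0$, $-\kappa_1$,
$-\kappa_2$, where
\begin{align*}
\kappa_0=2\psi'+\tau\psi'',\quad\kappa_1=\psi',\quad\kappa_2=\psi/\tau.
\end{align*}

The curvature operator of a K\"ahler metric vanishes on bivectors of
types $(2,0)$ and $(0,2)$. On a bivector $\xi=(\xi_{a\bar b})$ of type
$(1,1)$, its Hermitian form is a negative multiple of
\begin{align*}
&\kappa_0|\xi_{0\bar0}|^2+2\kappa_1\Ree(\xi_{0\bar0}\bar s)+\kappa_2|s|^2\\
&\quad+\kappa_1\sum_i\bigl(|\xi_{0\bar i}|^2+|\xi_{i\bar0}|^2\bigr)
+\kappa_2\sum_{i,j}|\xi_{i\bar j}|^2,\qquad s=\sum_i\xi_{i\bar i}.
\end{align*}
This is non-negative, since all $\kappa_a\ge0$ and
$\kappa_0\kappa_2\ge2\psi'\ge\kappa_1^2$. For the complex hyperbolic metric
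we have $(\kappa_0,\kappa_1,\kappa_2)=(2,1,1)$, and the form is positive
definite.
\end{proof}

\subsection{The $\CAT(0)$ property}
We give $X_N$ the length metric defined by $g_X$.

\begin{prop}\label{prop:conical}
The space $X_N$ is a conical space with $K\le0$. The group $G$ is word
hyperbolic, and $H^{2n}(G',\QQ)\ne0$ for every finite index subgroup
$G'\subset G$. If $\Gamma$ is deep, then $B_\Gamma^*$ is aspherical.
\end{prop}
\begin{proof}
Near $v=v_c$ we have $\psi=\beta$. With $\tau=\beta r^2$, the metric
(\ref{metric}) becomes
\begin{align*}
dr^2+r^2g_S,\quad g_S=\beta|dz|^2+\tfrac14\beta^2\theta^2.
\end{align*}
This is the cone over $S_v=(N_c\backslash\partial H_c,g_S)$.
The metric of the horosphere is $|dz|^2+\theta^2/4$, so $g_S$ is at least
$\beta^2$ times that metric. Hence non-contractible loops in $S_v$ are longer
than $2\pi$.

A contractible closed geodesic in $S_v$ would lift to a closed geodesic in
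$\CC^{n-1}\times\RR$. The dilation
$(z,\Ree w)\mapsto(\lambda z,\lambda^2\Ree w)$ multiplies $|dz|^2$ by
$\lambda^2$ and $\theta^2$ by $\lambda^4$. So the length of the dilated
curve has positive derivative at $\lambda=1$, which is impossible for a
closed geodesic. Thus $S_v$ has no closed geodesic of length at most
$2\pi$.

By Lemma~\ref{lem:curv}, we have $K\le0$ on $X_N^\circ$. In particular the
cone has non-positive sectional curvature, so $S_v$ has sectional curvature
at most one. By~\cite[II.4.16]{BH} the space $S_v$ is $\CAT(1)$, and by
Berestovskii's theorem~\cite[II.3.14]{BH} its cone is $\CAT(0)$.
Hence $X_N$ is locally $\CAT(0)$. It is proper because it is locally compact
and $G$ acts cocompactly. Since it is simply connected, it is $\CAT(0)$ by
the Cartan-Hadamard theorem.

A flat plane in $X_N$ is connected and unbounded, so it would meet the thick
part, where the curvature is negative. Thus there is none, and $G$ is word
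hyperbolic by~\cite[III.H.1.5]{BH}. As $X_N$ is contractible and the action
is proper, we have
\begin{align*}
H^{2n}(G',\QQ)=H^{2n}(G'\backslash X_N,\QQ)\ne0.
\end{align*}
Finally, if $N_c=\Gamma_c$ for all $c$, then $G$ acts freely and $X_N$ is
the universal cover of $B_\Gamma^*$.
\end{proof}

\section{Homomorphisms from K\"ahler groups}\label{sec:hom}
In this section, we combine the results of the previous sections to prove
Theorem~\ref{intro:hom}. Let $G$ be a long filling, $X=X_N$, and
$\rho\colon\pi_1(Y)\to G$ a homomorphism, where $Y$ is a compact K\"ahler
manifold. The division into cases by the rank follows~\cite{Siu,CT}.

\subsection{Equivariant harmonic maps}
By~\cite[Theorem~2.6.4]{KS}, there is an energy minimizing sequence of
$\rho$-equivariant maps $f_k\colon\widetilde Y\to X$ with uniformly bounded
Lipschitz constants. Fix $y_0\in\widetilde Y$, and choose $g_k\in G$ such
that the points $g_kf_k(y_0)$ are bounded. Since $G$ acts properly and
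$\pi_1(Y)$ is finitely generated, only finitely many homomorphisms
$g_k\rho g_k^{-1}$ occur. We pass to a subsequence along which this
homomorphism is constant and $g_kf_k$ converges. By the lower
semi-continuity of the energy, a translate of the limit is a
$\rho$-equivariant harmonic map
\begin{align*}
f\colon\widetilde Y\to X.
\end{align*}
Let $\Omega=f^{-1}(X^\circ)$, and let $\partial f$ be the restriction of
$df$ to $T^{1,0}\Omega$. It takes values in $f^*TX^\circ\otimes\CC$.

\begin{prop}\label{prop:dichotomy}
Either $f$ is holomorphic or anti-holomorphic on $\widetilde Y$, or
$\partial f$ has rank at most one at every point of $\Omega$.
\end{prop}
\begin{proof}
We may assume that $f$ is not constant. Let $U$ be a connected component of
$\Omega$. We first show that $f(U)$ meets the thick part.
Otherwise $f(U)$ lies in the neighborhood $\{\tau\le\tau_1\}$ of a single
point $v\in\vV$. On $U$, the function $u=d_X(\vV,f)^2$ then equals
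$d_X(v,f)^2$, so it satisfies $\Delta u\ge2|df|^2$. It descends to a
continuous function on $Y$ and vanishes outside $\Omega$, so its supremum
over $U$ is attained in $U$. By the maximum principle, $f$ is constant on
$U$. Then $U$ is closed, hence $U=\widetilde Y$, a contradiction.

By Theorem~\ref{thm:Sampson}, we have $K(f_i,f_j)=0$. The curvature
operator is semi-definite, so $R(f_i,f_j)=0$. By the Koszul-Malgrange
theorem, the pull-back connections make $f^*T^{1,0}X^\circ$ and
$f^*T^{0,1}X^\circ$ into holomorphic vector bundles on $U$. As
$f_{i\bar j}=0$, the corresponding components $(\partial f)'$ and
$(\partial f)''$ of $\partial f$ are holomorphic.

Let $E$ be the image of $\partial f$ at a point over the thick part.
By Lemma~\ref{lem:curv}, we have
\begin{align*}
Z'\otimes W''=W'\otimes Z''\quad\text{for all }Z,W\in E.
\end{align*}
If $E$ lies neither in $T^{1,0}$ nor in $T^{0,1}$, then some $Z\in E$ has
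$Z'\ne0$ and $Z''\ne0$. The above identity then gives $E=\CC Z$.
So a non-empty open subset of $U$ is covered by the three analytic subsets
\begin{align*}
\{\wedge^2\partial f=0\},\quad\{(\partial f)''=0\},\quad
\{(\partial f)'=0\}.
\end{align*}
One of them equals $U$. If it is the first one for every $U$, we are done.

Otherwise, after conjugating the complex structure of $Y$ if necessary,
$f$ is holomorphic on some component $U$. Let $y\in\partial U$, so that
$v=f(y)\in\vV$. Choose holomorphic functions $\zeta_1,\ldots,\zeta_k$ near
$v$ whose only common zero is $v$. On a small ball $B$ around $y$, we extend
$\zeta_j\circ f|_{U\cap B}$ by zero. The resulting functions are continuous,
and holomorphic where they do not vanish. By Rad\'o's theorem, they are
holomorphic on $B$. Their common zero set is $B\setminus U$, which is
therefore a proper analytic subset of $B$.

It follows that the closure of $U$ is open. So $U$ is dense in
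$\widetilde Y$ and its complement is analytic. The map $f$ is continuous,
hence holomorphic on $\widetilde Y$ by Riemann's extension theorem.
\end{proof}

\subsection{Disjoint hypersurfaces}
We need the following lemma. The argument is due to Totaro~\cite{To}.

\begin{lem}\label{lem:fibration}
Suppose that $\dim Y\ge2$, and that $Y$ contains uncountably many pairwise
disjoint, connected, smooth, compact complex hypersurfaces. Then one of them
is a smooth fiber of a holomorphic map from $Y$ onto a curve with connected
fibers.
\end{lem}
\begin{proof}
We may assume that all the hypersurfaces have the same integral cohomology
class $[D]$. Then $[D]^2=0$. Take three of them, $D_1,D_2,D_3$.

Suppose that $\Pic^0(Y)\to\Pic^0(D_3)$ has finite kernel. The line bundle
$\mathcal{O}(D_1-D_2)$ lies in the kernel. So $kD_1$ and $kD_2$ span a base
point free pencil for some $k>0$.

Otherwise, the map from $Y$ to the cokernel of $\Alb(D_3)\to\Alb(Y)$ is
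non-constant and contracts $D_3$. The pull-back $\alpha$ of a K\"ahler form
is semi-positive, and $[\alpha][D]=0$. By the Hodge index theorem,
$[\alpha]$ is proportional to $[D]$. Hence $[\alpha]^2=0$, and the image of
the map is a curve.

In both cases, the Stein factorization gives a fibration whose fiber class
is proportional to $[D]$. All of our hypersurfaces then lie in fibers, and
only finitely many of them lie in singular fibers.
\end{proof}

\subsection{The factorization theorem}
For a fibration $Y\to C$ with connected fibers, we give $C$ the orbifold
structure defined by the multiple fibers. For a smooth fiber $D$, there is
an exact sequence (see~\cite{CKO})
\begin{align}\label{orb}
\pi_1(D)\to\pi_1(Y)\to\pi_1^{\rm orb}(C)\to1.
\end{align}

\begin{thm}\label{thm:hom}
If $f$ is neither holomorphic nor anti-holomorphic, then $\rho$ factors
through a virtually free group, or through $\pi_1^{\rm orb}(C)$ for a
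fibration $Y\to C$.
\end{thm}
\begin{proof}
We may assume that $\dim Y\ge2$. By Proposition~\ref{prop:dichotomy}, the
kernel of $df$ contains a complex hyperplane at every point of $\Omega$.
In particular the real rank of $df$ is at most two. Let $\hH^2$ be the two
dimensional Hausdorff measure on $X$. By the Sard-Federer
theorem~\cite[3.4.3]{Fe}, the set
\begin{align*}
\Lambda=\vV\cup G\cdot f\bigl(\{y\in\Omega:\rank df_y\le1\}\bigr)
\end{align*}
satisfies $\hH^2(\Lambda)=0$.

First suppose that $df$ has rank two somewhere. Then $\hH^2(f(\Omega))>0$,
so $f(\Omega)\setminus\Lambda$ meets uncountably many $G$-orbits.
By the constant rank theorem, the preimage of such an orbit is a closed
smooth complex hypersurface in $\widetilde Y$. It descends to a compact
hypersurface in $Y$, and different orbits give disjoint hypersurfaces.
Let $D$ be a connected component of one of them. The group
$\rho(\pi_1(D))$ fixes a point of $X^\circ$, so it is trivial.
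By Lemma~\ref{lem:fibration} and (\ref{orb}), the homomorphism $\rho$
factors through $\pi_1^{\rm orb}(C)$.

Next suppose that the rank is at most one everywhere. Then
$G\cdot f(\widetilde Y)$ is a closed subset of $X$ with $\hH^2$-measure zero.
We triangulate a compact core of $B_\Gamma$ smoothly, cone off its boundary,
and lift the result to $X$. This gives a $G$-invariant bi-Lipschitz
triangulation, and $G$ acts freely on the simplices of positive dimension.

In each simplex of top dimension, we project radially to the boundary from
an interior point outside $G\cdot f(\widetilde Y)$, choosing these points
equivariantly. The new image again has $\hH^2$-measure zero. So we can
repeat this in all dimensions down to two. We obtain a $\rho$-equivariant map
from $\widetilde Y$ to the one skeleton $\Theta$ of $X$. It lifts to the
universal cover of $\Theta$. Hence $\rho$ factors through the group of all
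lifts of elements of $G$ to this tree. That group acts properly and
cocompactly on the tree, so it is virtually free.
\end{proof}

\section{Applications to minimal compactifications}\label{sec:appl}
In this section, we prove Theorem~\ref{intro:Kahler} and
Theorem~\ref{intro:rigid}. In both proofs we use that virtually free groups
and the groups $\pi_1^{\rm orb}(C)$ have rational cohomological dimension at
most two.

\subsection{Fillings which are not K\"ahler groups}
We show that a holomorphic quasi-isometry from a simply connected complex
manifold to $X_N$ forces each $A_c$ to be simply connected.

\begin{thm}\label{thm:Kahler}
Let $G$ be a long filling and $Y$ a compact K\"ahler manifold. Suppose that
there is a homomorphism $\rho\colon\pi_1(Y)\to G$ with finite kernel, whose
image has finite index. Then every $A_c$ is simply connected.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:conical}, we have $H^{2n}(\pi_1(Y),\QQ)\ne0$.
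So $\pi_1(Y)$ has no homomorphism with finite kernel to a group of rational
cohomological dimension at most two. By Theorem~\ref{thm:hom}, we may assume
that there is a $\rho$-equivariant holomorphic map
$f\colon\widetilde Y\to X=X_N$. It is a quasi-isometry, since $\pi_1(Y)$ acts
properly and cocompactly on both sides.

Fix $v=v_c$, and identify $S=S_v$ with a small metric sphere around $v$.
The geodesics issuing from $v$ define a continuous retraction
\begin{align*}
\varpi\colon X\setminus\{v\}\to S.
\end{align*}
Inside $U_c$, only $\Imm w$ varies along these geodesics. So
$\pr\circ\varpi=\pr$ on $U_c\setminus\{v\}$. Let $S'\to S$ be the pull-back
of the universal cover of $A_c$ by $\pr\colon S\to A_c$. The fibers of
$\pr$ are connected, so $S'$ is connected. We have to show that $S'\to S$
has degree one.

We first claim that the map
\begin{align*}
\varpi\circ f\colon\widetilde Y\setminus f^{-1}(v)\to S
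\end{align*}
lifts to $S'$. The set $f^{-1}(v)$ is a proper analytic subset of
$\widetilde Y$. As (\ref{modif}) is a modification, $\pr\circ f$ is a
meromorphic map from $f^{-1}(U_c)$ to $A_c$. It is holomorphic outside an
analytic subset $I\subset f^{-1}(v)$ of codimension at least two in
$\widetilde Y$. Thus $\pr\circ\varpi\circ f$ extends continuously to
$\widetilde Y\setminus I$. This manifold is simply connected, so the
extension lifts to the universal cover of $A_c$. The claim follows.

For large $R$, choose a compact region of $X$ which contains the ball of
radius $R$ around $v$, and whose boundary is a smooth closed real
hypersurface $T\subset X^\circ$. The cycles $T$ and $S$ are homologous in
$X\setminus\{v\}$. Hence $\varpi|_T\colon T\to S$ has degree one.

We triangulate $T$ with edges of length at most one, and let $T^{(1)}$ be
the one skeleton. Since $f$ is a quasi-isometry, there is a continuous map
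$s\colon T^{(1)}\to\widetilde Y$ with
\begin{align*}
d_X\bigl(f(s(p)),p\bigr)\le C\quad\text{for all }p\in T^{(1)},
\end{align*}
where $C$ does not depend on $R$. Indeed we can use a quasi-inverse of $f$
on the vertices, and minimizing geodesics on the edges.

For $R>C$, the geodesic homotopy between $f\circ s$ and the inclusion of
$T^{(1)}$ avoids $v$. By the claim, $\varpi|_{T^{(1)}}$ lifts to $S'$.
Every loop in $T$ can be moved into $T^{(1)}$, so $\varpi|_T$ lifts to $S'$
as well. The degree of a map which lifts to $S'$ is zero if $S'$ is not
compact, and is divisible by the degree of $S'\to S$ otherwise.
As $\varpi|_T$ has degree one, we obtain $S'=S$.
\end{proof}

\begin{cor}\label{cor:deep}
For a deep lattice $\Gamma$, the following conditions are equivalent:
\begin{enumerate}
\item $\pi_1(B_\Gamma^*)$ is the fundamental group of a smooth projective
variety;
\item a finite index subgroup of $\pi_1(B_\Gamma^*)$ is a K\"ahler group;
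\item $\Gamma_c\backslash\CC^{n-1}$ is simply connected for every $c$.
\end{enumerate}
They fail whenever one of the groups $\Gamma_c$ is unipotent.
\end{cor}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Theorem~\ref{thm:Kahler}.
Suppose that (3) holds. Replacing each $U_c$ by $\widehat U_c$ in
$B_\Gamma^*$ gives the toroidal compactification. Each $\widehat U_c$ is
simply connected, so this does not change the fundamental group. The
toroidal compactification has quotient singularities, and resolving these
does not change the fundamental group either~\cite[Theorem~7.8]{Ko}.
The resulting manifold is bimeromorphic to a projective resolution of
$B_\Gamma^*$, so (1) holds. If $\Gamma_c$ is unipotent, then
$\Gamma_c\backslash\CC^{n-1}$ is a torus of positive dimension, and (3)
fails.
\end{proof}

\subsection{Strong rigidity}
Finally we apply Theorem~\ref{thm:hom} to a resolution of a normal variety.

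\begin{thm}\label{thm:rigid}
Let $\Gamma$ be deep, $Z$ a normal projective variety, and
$\phi\colon Z\to B_\Gamma^*$ a homotopy equivalence. Then $\phi$ is
homotopic to a holomorphic or anti-holomorphic isomorphism.
\end{thm}
\begin{proof}
Comparing the top homology groups, we see that $\dim Z=n$ and that $\phi$
has degree $\pm1$. Let $p\colon Y\to Z$ be a projective resolution, and let
$\rho$ be the homomorphism induced by $\phi\circ p$. By
Proposition~\ref{prop:conical}, the space $B_\Gamma^*$ is a classifying
space for $G=\pi_1(B_\Gamma^*)$. The map $H^{2n}(G,\QQ)\to H^{2n}(Y,\QQ)$ is
non-zero. So $\rho$ does not factor through a group of rational
cohomological dimension at most two. By Theorem~\ref{thm:hom}, after
replacing $Z$ by its complex conjugate if necessary, $\phi\circ p$ is
homotopic to a holomorphic map $\bar f\colon Y\to B_\Gamma^*$.

A curve contracted by $p$ has degree zero against the pull-back of an ample
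class of $B_\Gamma^*$, so it is contracted by $\bar f$. Since $Z$ is normal,
we have $\bar f=\phi'\circ p$ for a morphism $\phi'\colon Z\to B_\Gamma^*$.
The map $\pi_1(Y)\to\pi_1(Z)$ is surjective, so $\phi$ and $\phi'$ induce the
same homomorphism up to conjugation. Hence they are homotopic.

In particular $\phi'$ is injective on $H_2$, so it contracts no curve.
Thus $\phi'$ is a finite morphism of degree one onto a normal variety,
and it is an isomorphism.
\end{proof}

\end{document}
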